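\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ul}{\underline}
\newcommand{\ep}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\hh}{\hat h}
\newcommand{\cM}{\mathcal M}
\newcommand{\bc}{\mathbf c}
\newcommand{\sD}{\mathsf D}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sV}{\mathsf V}
\newcommand{\sP}{\mathsf P}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[A sharp condition for the plasma--vacuum problem]
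{A sharp condition for the Sobolev well-posedness of the plasma--vacuum
problem in incompressible MHD}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the three-dimensional plasma--vacuum interface problem in ideal
incompressible MHD when the two magnetic fields are collinear somewhere on the
interface. We give a condition on two Lie brackets at the collinear points. If
the vacuum field does not vanish on the interface, this condition is necessary
and sufficient for locally uniform solvability in $H^s$. The Taylor sign
condition is neither. It holds on open sets of initial velocities whose generic
element has no $H^s$ solution, and the problem can be well-posed when both it
and the non-collinearity condition fail.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Presentation of the problem}
Let $\Om=\T^2\times(-1,1)$ and $\Gamma^\pm=\T^2\times\{\pm1\}$. For a function
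$f$ of $x'=(x_1,x_2)$ with $|f|<1$, put
\[
\Gamma_f=\{x_3=f(x')\},\qquad \Om_f^\pm=\{x\in\Om:x_3\gtrless f(x')\},\qquad
N=(-\na f,1).
\]
A plasma with velocity $u$ and magnetic field $h$ fills $\Om_f^-$. The vacuum
$\Om_f^+$ carries a magnetic field $\hh$. The equations are
\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\pa_tu+u\cdot\na u-h\cdot\na h+\na p=0,\quad \dv u=0&&\text{in }\Om_f^-,\\
&\pa_th+u\cdot\na h-h\cdot\na u=0,\quad \dv h=0&&\text{in }\Om_f^-,\\
&\dv\hh=0,\quad\curl\hh=0&&\text{in }\Om_f^+,
\end{aligned}\right.
\end{equation}
with the boundary conditions
\begin{equation}\label{bc}
\left\{\begin{aligned}
&u\cdot N=\pa_tf,\quad h\cdot N=\hh\cdot N=0,\quad p=\hat p+\mathfrak gf
\quad\text{on }\Gamma_f,\\
&u_3=h_3=0\quad\text{on }\Gamma^-,\qquad \hh\times e_3=J\quad\text{on }\Gamma^+.
\end{aligned}\right.
\end{equation}
Here $\hat p=\frac12|\hh|^2$, the constant $\mathfrak g\in\R$ is the gravity
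(possibly zero), and $p$ is the total pressure plus $\mathfrak gx_3$. The
surface current $J(t,x')$ is given, smooth, horizontal and divergence free.

We write $\ul v(x')=v(x',f(x'))$. When a vector of $\R^3$ is combined with a
planar vector, only its first two components are used.

A \emph{state} is a triple $U=(f,u,h)$ in which $u,h$ are divergence free,
$u_3=h_3=0$ on $\Gamma^-$, and $\ul h\cdot N=0$. We put $\theta=\ul u\cdot N$.
At a given time, the state determines $\hh$. It also determines $\pa_t\hh$, as
the divergence free and curl free field with
\begin{equation}\label{dth}
\ul{\pa_t\hh}\cdot N=\dv(\theta\,\ul\hh),\qquad
\pa_t\hh\times e_3=\pa_tJ\ \text{ on }\Gamma^+,
\end{equation}
and it determines the pressure through
\begin{equation}\label{press}
\Delta p=\tr(\na h)^2-\tr(\na u)^2,\qquad \ul p=\ul{\hat p}+\mathfrak gf,\qquad
\pa_3p=0\ \text{ on }\Gamma^-.
\end{equation}
Throughout, $s\ge10$ is an integer and
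\[
\cM(U)=\|f\|_{H^s(\T^2)}+\|(u,h)\|_{H^s(\Om_f^-)}+\|\hh\|_{H^s(\Om_f^+)}
+(1-\|f\|_{L^\infty})^{-1}.
\]
An \emph{$H^s$ solution} on $[0,T]$ is a solution of \eqref{mhd}--\eqref{bc}
along which $\cM$ is bounded. Our aim is to decide which data launch such
solutions.

\subsection{Background and related works}
Two stability conditions for this problem go back to Trakhinin \cite{T2}. The
first is non-collinearity, that is, $h\times\hh\ne0$ on $\Gamma_f$. Under it,
Secchi--Trakhinin \cite{ST} solved the compressible problem. In the
incompressible case, Morando--Trakhinin--Trebeschi \cite{MTT} treated the
linearized problem, Sun--Wang--Zhang \cite{SWZ2} the nonlinear one, and
Liu--Xin \cite{LX} interfaces that are not graphs. The two-dimensional problem
is studied in \cite{LLuo}.

The second is the Taylor sign condition
\begin{equation}\label{taylor}
a:=\mathfrak g+\ul{\pa_3\hat p}-\ul{\pa_3p}>0.
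\end{equation}
When $\hh\equiv0$, it yields well-posedness in Sobolev spaces
\cite{HL1,GW,Zh,IPTT,HY}. Hao--Luo \cite{HL2} gave an ill-posedness example in
which it is violated.

Much less is known when $\hh\not\equiv0$ and the fields are collinear somewhere.
Trakhinin \cite{T3} obtained a linear $L^2$ estimate under \eqref{taylor} when
they are collinear everywhere. He also showed that the problem with frozen
coefficients is ill-posed exactly when both conditions fail, and proposed to
require \eqref{taylor} only at the collinear points; see \cite{T4}. The
nonlinear problem is listed as open in \cite{SWZ2,T4,LX}. In particular,
Liu--Xin \cite[Section 2]{LX} ask whether the standard Sobolev estimates hold
under \eqref{taylor}, uniformly in the surface tension. They point out that the
commutator of the material derivative with $\hh\cdot\na$ is not controlled by
the usual energy.

We show that the answer is negative, and we identify the condition that replaces
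\eqref{taylor}. The method comes from Li--Li \cite{LL}, who treated
current-vortex sheets with surface tension. They reduce the system to a scalar
equation for the interface as in Sun--Wang--Zhang \cite{SWZ1}, paralinearize it
as in Alazard--Burq--Zuily \cite{ABZ}, and symmetrize it to obtain bounds that
are uniform in a small parameter. In our problem the paralinearized operator has
double characteristics, so its first order part decides the outcome.

Several ingredients are classical for linear equations with double
characteristics. These are Melin's lower bound \cite{Me}, the conditions and the
rescaling method of Ivrii--Petkov \cite{IP} and H\"ormander \cite{Ho1}, and the
loss of derivatives for effectively hyperbolic operators, which appears already
in Oleinik's work \cite{Ol}. Our multiplier is a boundary analogue of
Trakhinin's secondary symmetrization \cite{T1}.

\subsection{Main results}
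On the interface, consider the vector fields
\[
D=\pa_t+\ul u\cdot\na,\qquad X=\ul h\cdot\na,\qquad Y=\ul\hh\cdot\na .
\]
The induction equation gives $[D,X]=0$. The other two brackets are
\[
[D,Y]=A\cdot\na,\quad A=D\ul\hh-Y\ul u,\qquad
[X,Y]=B\cdot\na,\quad B=X\ul\hh-Y\ul h .
\]
We regard $A,B$ as planar vectors. By \eqref{dth} and \eqref{press}, the
quantities $A,B,a$ are determined by the state. Define
\begin{gather*}
\alpha=A\cdot\xi,\qquad\beta=B\cdot\xi,\qquad
\lambda=\sqrt{(1+|\na f|^2)|\xi|^2-(\na f\cdot\xi)^2},\\
\Sigma=\{(x',\xi)\in\T^2\times\mathbb S^1:\ \ul h\cdot\xi=\ul\hh\cdot\xi=0\}.
\end{gather*}
The set $\Sigma$ lies over the collinear points. Our stability condition is
\begin{equation}\label{S}
|\alpha|<|\beta|\quad\text{and}\quad a\lambda+\sqrt{\beta^2-\alpha^2}>0
\qquad\text{on }\Sigma.
\end{equation}
It is void under non-collinearity. Let $\Xi=\ul h_1\ul\hh_2-\ul h_2\ul\hh_1$. At
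a collinear point with $h\neq0$, the first inequality says that
$|D\Xi|<|X\Xi|$. Thus the curve of collinear points must move along the field
lines, relative to the plasma, more slowly than the Alfv\'en waves.

We measure the distance between two states in $H^{s-1}$, after the flattening of
Section 2. The problem is called \emph{uniformly solvable at $U_0$} if there are
$\delta,T,M>0$ with the following property: every state $U_0'$ within distance
$\delta$ of $U_0$, with $\cM(U_0')\le\cM(U_0)+1$, launches an $H^s$ solution on
$[0,T]$ with $\cM\le M$.

\begin{theorem}\label{thm1}
Let $U_0$ be a state with $\cM(U_0)<\infty$ that satisfies \eqref{S}. Then the
problem is uniformly solvable at $U_0$. The solutions are unique among $H^s$
solutions, and they depend continuously on the data in $C([0,T];H^{s-1})$.
\end{theorem}

For the converse, fix $f_0\in H^{s+1}$ and $h_0\in H^s$. Let $\mathcal X$ be the
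Banach space of divergence free fields $u\in H^s(\Om_{f_0}^-)$ with $u_3=0$ on
$\Gamma^-$.

\begin{theorem}\label{thm2}
Let $U_0=(f_0,u_0,h_0)$ be a state with $f_0\in H^{s+1}$ and $u_0,h_0\in H^s$.
Assume that at some point of $\Sigma$ either
\begin{equation}\label{U1}
|\alpha|>|\beta|,
\end{equation}
or
\begin{equation}\label{U2}
|\alpha|<|\beta|\quad\text{and}\quad a\lambda+\sqrt{\beta^2-\alpha^2}\le0 .
\end{equation}
\begin{itemize}
\item[1.] For all $\delta,T,M>0$ there is $u_0'\in\mathcal X$ with
$\|u_0'-u_0\|_{H^s}<\delta$ such that $(f_0,u_0',h_0)$ has no solution on
$[0,T]$ with $\cM\le M$.
\item[2.] Suppose that \eqref{U1} holds, or that \eqref{U2} holds with strict
inequality. Then, for $u_0'$ in a dense $G_\delta$ subset of a neighborhood of
$u_0$ in $\mathcal X$, the state $(f_0,u_0',h_0)$ has no $H^s$ solution on any
time interval.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
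Let $f_0\in H^{s+1}$ and $u_0,h_0\in H^s$, and suppose that $\hh_0$ has no zero
on $\Gamma_{f_0}$. Then the problem is uniformly solvable at $U_0$ if and only
if \eqref{S} holds.
\end{corollary}

\begin{remark}
Choose $J$ constant so that $\hh_0=e_1$ when $f_0=0$. For $b\neq0$, take
\[
f_0=0,\qquad h_0=e_1+b\sin x_1\,e_2,\qquad u_0=c\sin x_1\,e_2 .
\]
Then $\Sigma=\{\sin x_1=0,\ \xi=\pm e_2\}$. On this set $|\alpha|=|c|$,
$|\beta|=|b|$ and $a\lambda=\mathfrak g$. So the problem is uniformly solvable
exactly when
\[
|c|<|b|\quad\text{and}\quad \mathfrak g>-\sqrt{b^2-c^2}.
\]
If $|c|>|b|$, it is ill-posed however large the Taylor coefficient is. If
$|c|<|b|$, it is well-posed for a range of negative Taylor coefficients,
although the problem with frozen coefficients is then ill-posed.
\end{remark}

Section 2 collects the elliptic estimates. Section 3 introduces a regularized
system and derives the equation of the interface. The energy estimate for that
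equation is in Section 4. Theorem \ref{thm1} is proved in Section 5, and Theorem
\ref{thm2} and Corollary \ref{cor} in Section 6. Section 7 contains some
consequences and states what is left open.

\section{Reference domain, elliptic estimates and Dirichlet--Neumann operator}
We put $r=s-\frac12$ and $\Lambda=(1-\Delta)^{1/2}$ on $\T^2$. The symbols
$\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ denote the norm and the product of
$L^2$. The paradifferential operators $T_b$ and the remainder $R(\cdot,\cdot)$
are recalled in the Appendix. Constants may depend on $s,\mathfrak g,J$.

The maps $\Psi_f^\pm(x',y)=(x',f+y(1\mp f))$ send the slabs $0<\pm y<1$ onto
$\Om_f^\pm$. They preserve $H^k$ for $k\le s$ when $f\in H^s$. Functions on
different domains are compared after composition with these maps. Conjugating a
fixed Sobolev extension by $\Psi_f^\pm$ gives an extension operator $E_f$ to
$\T^2\times\R$, whose range is supported in $|x_3|\le5$.

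We use the following standard estimates; see \cite{SWZ1} and
\cite[Section 4]{SWZ2}.

\begin{lemma}\label{ell}
Let $k\ge3$ and $1\le j\le k$ be integers, and let $f\in H^{k+1/2}$. The
constants below depend on $\|f\|_{H^{k+1/2}}$ and $1-\|f\|_{L^\infty}$.
\begin{itemize}
\item[1.] Consider the Poisson equation in $\Om_f^\pm$, with a Dirichlet or
Neumann condition on each boundary component. Its solution is bounded in
$H^{j+1}$ by the source in $H^{j-1}$, the Dirichlet data in $H^{j+1/2}$ and the
Neumann data in $H^{j-1/2}$. The pure Neumann problem requires the usual
compatibility condition and normalization.
\item[2.] For vector fields on $\Om_f^\pm$,
\[
\|v\|_{H^j}\le C\big(\|(\dv v,\curl v)\|_{H^{j-1}}+\|\ul v\cdot N\|_{H^{j-1/2}}
+b^\pm(v)\big),
\]
where $b^-(v)=\|v_3\|_{H^{j-1/2}(\Gamma^-)}+\|v\|$ and
$b^+(v)=\|v\times e_3\|_{H^{j-1/2}(\Gamma^+)}$.
\end{itemize}
\end{lemma}

After flattening, these problems have coefficients that are smooth functions of
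$(f,\na f)$. In norms below the top order, their solutions are therefore locally
Lipschitz in $f$, and the problems can be differentiated in time.

In the rest of this section $f\in H^s$, and $C$ depends on $\|f\|_{H^s}$ and
$1-\|f\|_{L^\infty}$. For $v:\T^2\to\R^3$, put
$T_N\cdot v=v_3-T_{\na f}\cdot v$. Then
\begin{equation}\label{bony}
N\cdot v=T_N\cdot v-T_v\cdot\na f-R(v,\na f).
\end{equation}
Consequently
$N\cdot\pa_iv-\pa_i(T_N\cdot v)=T_{\pa_i\na f}\cdot v-T_{\pa_iv}\cdot\na f
-R(\pa_iv,\na f)$, and
\begin{equation}\label{TN}
\|N\cdot\pa_iv-\pa_i(T_N\cdot v)\|_{H^{s-3/2}}\le C\|v\|_{H^{s-3/2}},
\qquad i=1,2.
\end{equation}

The next lemma recovers $H^s$ fields, although $N$ is only in $H^{s-1}$. It is a
paradifferential form of an estimate of Shatah--Zeng \cite{SZ}.

\begin{lemma}\label{rec}
Let $v\in H^s$ be one of the fields $u$, $h$, $u\pm h$, $\hh$ of a state. Then
\[
\|v\|_{H^s}\le C\big(1+\|v\|_{H^{s-1}}+\|\curl v\|_{H^{s-1}}
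+\|T_N\cdot\ul v\|_{H^r}\big).
\]
\end{lemma}
\begin{proof}
Let $\chi_i\in H^{s-1}$ be an extension of $\pa_if$ that vanishes near the wall,
and put $v^{(i)}=\pa_iv+\chi_i\pa_3v$. The divergence and the curl of $v^{(i)}$
are bounded in $H^{s-2}$ by the right-hand side. Its trace on $\Gamma_f$ is
$\pa_i\ul v$, whose normal component is estimated by \eqref{TN}. On the wall,
$v^{(i)}_3=0$ or $v^{(i)}\times e_3=\pa_iJ$. So Lemma \ref{ell} bounds $v^{(i)}$
in $H^{s-1}$. With $\nu=(-\chi_1,-\chi_2,1)$, we have
\[
\nu\cdot\pa_3v=-\sum_{i=1,2}v^{(i)}_i,\qquad
\nu\times\pa_3v=\curl v-\sum_{i=1,2}e_i\times v^{(i)} .
\]
These identities bound $\pa_3v$, and hence $\na v$, in $H^{s-1}$.
\end{proof}

Let $\mathcal H^\pm\psi$ be the harmonic extension of $\psi$ to $\Om_f^\pm$ with
zero Neumann data on the wall. The Dirichlet--Neumann operators are
$\mathcal N^\pm\psi=\mp N\cdot\ul{\na\mathcal H^\pm\psi}$. The paralinearization
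formula \cite[Proposition 3.14]{ABZ}, stated on $\T^2$ in
\cite[Lemma 4.3]{LL}, gives
\begin{equation}\label{DN}
\|\mathcal N^\pm\psi-T_\lambda\psi\|_{H^j}\le C\|\psi\|_{H^j},\qquad
3<j\le s-\tfrac32 .
\end{equation}
Indeed, the other terms of that formula are a term of order zero in $\psi$, a
remainder in $H^{j+1/2}$, and first order operators applied to $f$ whose
coefficients are bounded by $\|\psi\|_{H^j}$.

\begin{lemma}\label{para}
For functions on $\Om_f^\pm$ and integers $5\le k\le s$,
\begin{gather}
\|N\cdot\ul{\na\Phi}\pm T_\lambda\ul\Phi\|_{H^{k-3/2}}
\le C(\|\Phi\|_{H^{k-1}}+\|\Delta\Phi\|_{H^{k-2}}),\label{pa1}\\
\big\|T_N\cdot\ul{\na\phi}\pm T_\lambda(\ul\phi-T_{\ul{\pa_3\phi}}f)\big\|_{H^r}
\le C(\|\phi\|_{H^s}+\|\Delta\phi\|_{H^{s-1}}).\label{pa2}
\end{gather}
\end{lemma}
\begin{proof}
The function $\Phi-\mathcal H^\pm\ul\Phi$ vanishes on $\Gamma_f$. Multiply it by
a cutoff in $x_3$ and apply Lemma \ref{ell}. It is then bounded in $H^k$ near
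$\Gamma_f$, and \eqref{pa1} follows from \eqref{DN}.

For \eqref{pa2}, put $\chi_i=\mathcal H^\pm\pa_if$ and
$\Phi=\pa_i\phi+\chi_i\pa_3\phi$. Then $\Phi\in H^{s-1}$,
$\ul\Phi=\pa_i\ul\phi$, and
\begin{gather*}
\Delta\Phi=\pa_i\Delta\phi+\chi_i\pa_3\Delta\phi+2\na\chi_i\cdot\na\pa_3\phi
\in H^{s-2},\\
N\cdot\ul{\na\Phi}=N\cdot\pa_i\ul{\na\phi}+\ul{\pa_3\phi}\;N\cdot\ul{\na\chi_i}.
\end{gather*}
Apply \eqref{pa1} with $k=s$ to $\Phi$ and to $\chi_i$. Modulo terms bounded in
$H^{s-3/2}$, we obtain
\[
N\cdot\pa_i\ul{\na\phi}
=\mp\big(T_\lambda\pa_i\ul\phi-\ul{\pa_3\phi}\,T_\lambda\pa_if\big)
=\mp\pa_iT_\lambda\big(\ul\phi-T_{\ul{\pa_3\phi}}f\big).
\]
The second equality uses symbolic calculus, together with $\ul\phi\in H^r$ and
$\ul{\pa_3\phi}\in H^{s-3/2}$. By \eqref{TN}, this bounds the gradient of the
function in \eqref{pa2}. Its $L^2$ norm is bounded directly.
\end{proof}

\section{Reformulation of the problem}
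\subsection{A regularized system}
Put $z_\pm=u\pm h$ and $L=-\Delta\pa_t+\Delta^2$, the latter acting on functions
of $(t,x')$. For $0\le\ep\le1$, we seek a family of states such that
\begin{equation}\label{reg}
\pa_tf=\theta,\qquad(\pa_t+z_\mp\cdot\na)z_\pm+\na(p+\pi)=0\quad
\text{in }\Om_f^- .
\end{equation}
Here $p$ is given by \eqref{press}, and $\pi$ is harmonic with
$N\cdot\ul{\na\pi}=\ep Lf$ and $\pa_3\pi=0$ on $\Gamma^-$. For $\ep=0$ this is
\eqref{mhd}--\eqref{bc}. The induction equation is unchanged, so $[D,X]=0$ for
every $\ep$. We put
\[
\cM_\ep=\cM+\ep^{1/2}\|f\|_{H^{s+3/2}},\qquad
\mathcal Q=2\ul u\cdot\na\theta
+\sum_{j,k=1,2}(\ul u_j\ul u_k-\ul h_j\ul h_k)\pa_j\pa_kf .
\]
For any family of states with $\pa_tf=\theta$, applying $D\mp X$ to
$\ul z_\pm\cdot N=\theta$ gives
\begin{equation}\label{kin}
N\cdot\ul{(\pa_t+z_\mp\cdot\na)z_\pm}=\pa_t^2f+\mathcal Q .
\end{equation}
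Also $N\cdot\ul{z_+\cdot\na z_-}=\mathcal Q-\dv(\theta\ul z_-)$, because
$N\cdot\ul{\pa_3z_-}=-\dv\ul z_-$. Hence
\begin{equation}\label{mean}
\int_{\T^2}\mathcal Q=\int_{\Om_f^-}\tr(\na z_+\na z_-)=-\int_{\Om_f^-}\Delta p .
\end{equation}
A solution of \eqref{reg} therefore satisfies
\begin{equation}\label{plate}
\pa_t^2f+\ep Lf=\mathfrak F:=-\mathcal Q-N\cdot\ul{\na p},
\end{equation}
and $\mathfrak F$ has mean zero for every state.

We collect the coefficients in $\bc=(\na f,\ul u,\ul h,\ul\hh,a,A,B)$. By Lemma
\ref{ell}, on sets where $\cM$ is bounded, $\bc\in W^{3,\infty}$ depends
continuously on $t$ and on $U\in H^{s-1}$.

\begin{lemma}\label{low}
Let $U$ solve \eqref{reg} with $\cM_\ep\le M$. Then
$\|\na\pi\|_{H^{s-4}}\le C(M)\ep$ and
\begin{gather*}
\|p\|_{H^s}+\|\bc\|_{W^{3,\infty}}+\|\pa_t\bc\|_{W^{3,\infty}}\le C(M),\\
\|(f,u,h,\hh)(t)-(f,u,h,\hh)(t')\|_{H^{s-1}}\le C(M)|t-t'|^{1/4}.
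\end{gather*}
\end{lemma}
\begin{proof}
We have $\theta\in H^{s-1}$ and $Lf\in H^{s-4}$, so Lemma \ref{ell} gives the
bounds on $p$ and $\pi$. By \eqref{reg} and \eqref{plate}, $\pa_tz_\pm$ and
$\pa_t^2f$ are bounded in $H^{s-4}$. By \eqref{dth} and its time derivative,
$\pa_t\hh$ is bounded in $H^{s-2}$ and $\pa_t^2\hh$ in $H^{s-5}$.
Differentiating \eqref{press} bounds $\pa_tp$ in $H^{s-4}$. Thus $\bc$ and
$\pa_t\bc$ are bounded in $H^{s-11/2}(\T^2)\subset W^{3,\infty}$. The last
inequality follows by interpolation between $H^{s-4}$ and $H^s$.
\end{proof}

\subsection{Evolution of the interface}
We introduce the paradifferential operators
\begin{gather*}
\sD=\pa_t+T_{\ul u}\cdot\na,\qquad \sX=T_{\ul h}\cdot\na,\qquad
\sY=T_{\ul\hh}\cdot\na,\\
\sP=\sD^2-\sX^2-\sY^2+T_{a\lambda}.
\end{gather*}
By \eqref{bony} and the boundary conditions,
\begin{equation}\label{good}
(\sD\pm\sX)f=T_N\cdot\ul z_\pm-R(\ul z_\pm,\na f),\qquad
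\sY f=T_N\cdot\ul\hh-R(\ul\hh,\na f).
\end{equation}
The remainders are bounded in $H^{r+1}$ by the $H^{s-1}$ norms of
$f,z_\pm,\hh$.

\begin{proposition}\label{main}
If $U$ solves \eqref{reg} with $\cM_\ep\le M$, then
\[
\|(\sP+\ep L)f\|_{H^r}\le C(M).
\]
\end{proposition}
\begin{proof}
Write $\equiv$ for equality modulo terms bounded in $H^r$ by $C(M)$. The traces
$\ul z_\pm,\ul\hh$ lie in $H^r$. Since $\hh\cdot\na\hh=\na\hat p$, we have
\[
(D\mp X)\ul z_\pm=-\ul{\na(p+\pi)},\qquad Y\ul\hh=\ul{\na\hat p}.
\]
Replacing $D,X,Y$ by $\sD,\sX,\sY$ here produces only terms
$T_{\na v}\cdot w+R(\na v,w)$ with $v,w\in H^r$. These are $\equiv0$.

The commutators of $\sD,\sX,\sY$ with $T_N$ have order zero. By Lemma \ref{low},
the time derivatives of the remainders in \eqref{good} are bounded in
$H^{2s-13/2}\subset H^r$. Apply $\sD\mp\sX$ to the first identity in
\eqref{good} and average over the two signs. Apply $\sY$ to the second identity.
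This gives
\[
(\sD^2-\sX^2)f\equiv-T_N\cdot\ul{\na(p+\pi)},\qquad
\sY^2f\equiv T_N\cdot\ul{\na\hat p}.
\]
By \eqref{bony}, $T_N\cdot\ul{\na\pi}\equiv\ep Lf$, because
$\|T_{\ul{\na\pi}}\cdot\na f\|_{H^r}\le C(M)\ep\|f\|_{H^{s+1/2}}\le C(M)$.
Finally, $\Delta p$ and $\Delta\hat p=|\na\hh|^2$ are bounded in $H^{s-1}$. So
\eqref{pa2} yields
\begin{align*}
(\sD^2-\sX^2-\sY^2+\ep L)f
&\equiv-T_\lambda(\ul p-T_{\ul{\pa_3p}}f)
+T_\lambda(\ul{\hat p}-T_{\ul{\pa_3\hat p}}f)\\
&\equiv-T_\lambda T_af\equiv-T_{a\lambda}f.\qedhere
\end{align*}
\end{proof}

\subsection{Equations for the vorticity and current}
Taking the curl of \eqref{reg} gives
\[
(\pa_t+z_\mp\cdot\na)\curl z_\pm=-\sum_{k=1}^3\na(z_\mp)_k\times\pa_kz_\pm .
\]
The fields $\pa_t+z_\mp\cdot\na$ are tangent to the moving boundary. The usual
transport estimate therefore gives, when $\cM_\ep\le M$,
\begin{equation}\label{vort}
\|\curl z_\pm(t)\|_{H^{s-1}}^2\le\|\curl z_\pm(0)\|_{H^{s-1}}^2+C(M)t .
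\end{equation}

\section{Energy estimates for the linearized system}
Let $U$ solve \eqref{reg} with $\cM_\ep\le M$. For a real function
$\eta(t,x')$, define
\[
e_k(\eta)^2=\|(\sD\eta,\sX\eta,\sY\eta)\|_{H^k}^2+\|\eta\|_{H^{k+1/2}}^2
+\ep\|\eta\|_{H^{k+2}}^2 .
\]
By symbolic calculus, $e_k(\eta)$ is equivalent to $e_0(\Lambda^k\eta)$, with
constants depending on $k$ and $\|\bc\|_{W^{3,\infty}}$. For
$\mathsf Z=\sD,\sX,\sY$ we have
\[
[\Lambda^k,\mathsf Z^2]=2[\Lambda^k,\mathsf Z]\mathsf Z
+[\mathsf Z,[\Lambda^k,\mathsf Z]].
\]
The operators $[\Lambda^k,\mathsf Z]$, $[\mathsf Z,[\Lambda^k,\mathsf Z]]$ and
$[\Lambda^k,T_{a\lambda}]$ have order $k$. Hence
\begin{equation}\label{comm}
\|[\Lambda^k,\sP]\eta\|\le C(M)e_k(\eta).
\end{equation}
The stability condition has not been used so far. For the rest of this section
we fix a state $U_0$ that satisfies \eqref{S}, with coefficients $\bc_0$.

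\subsection{Construction of the multiplier}
The commutator $[\sD,\sY]$ is not controlled by $e_0$. We cancel it against
$[\sX,\sY]$.

\begin{lemma}\label{mult}
There are $\delta_0,c_0,C_0>0$ with the following property. For every state with
$\|\bc-\bc_0\|_{W^{3,\infty}}\le\delta_0$, there are functions
$\kappa,\kappa_1,\kappa_2$, given by fixed smooth functions of $(x',\bc(x'))$,
such that
\begin{equation}\label{span}
A=\kappa B+\kappa_1\ul h+\kappa_2\ul\hh,\qquad|\kappa|\le1-c_0 .
\end{equation}
Moreover, every real $G\in H^1$ satisfies
\begin{multline}\label{melin}
\|\sX G\|^2-\|T_\kappa\sX G\|^2+\|\sY G\|^2+\langle T_{a\lambda}G,G\rangle\\
\ge c_0\big(\|\sX G\|^2+\|\sY G\|^2+\|G\|_{H^{1/2}}^2\big)-C_0\|G\|^2 .
\end{multline}
\end{lemma}
\begin{proof}
Consider first $\bc=\bc_0$, and let $\Sigma'$ be the projection of $\Sigma$ to
$\T^2$. Near a point outside $\Sigma'$, expand $A$ in the basis $\ul h,\ul\hh$
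and take $\kappa=0$.

At a point of $\Sigma'$ we have $\beta\ne0$. By the formula for $B$, one of
$\ul h,\ul\hh$ is then nonzero; call it $v$. The vectors $B,v$ form a basis
nearby, and we expand $A$ in this basis. Pairing with $\xi$ shows that the
coefficient of $B$ equals $\alpha/\beta$ on $\Sigma$. It therefore has modulus
less than $1$ in a neighborhood.

Glue these expansions with a finite partition of unity. This gives \eqref{span},
with $\kappa=\alpha/\beta$ on $\Sigma$. By Cramer's rule, the same formulas
apply to all $\bc$ close to $\bc_0$.

Put $\gamma=\sqrt{1-\kappa^2}$. For $\bc=\bc_0$ we have
$\gamma|\beta|=\sqrt{\beta^2-\alpha^2}$ on $\Sigma$. Choose $0<\vartheta<1$ with
$a\lambda+\vartheta\gamma|\beta|>0$ on $\Sigma$. Choose a smooth real symbol
$\mu$, homogeneous of degree zero, with $|\mu|\le1$ and
$\mu=\operatorname{sgn}\beta$ on $\Sigma$. By compactness, there are $K,c>0$
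such that
\[
a\lambda+\vartheta\mu\gamma\beta
+K|\xi|^{-1}\big((\ul h\cdot\xi)^2+(\ul\hh\cdot\xi)^2\big)\ge c|\xi| .
\]
This persists for $\bc$ close to $\bc_0$.

Put $\mathfrak r=\|G\|(\|G\|+\|\sX G\|+\|\sY G\|)$. The term containing $K$
contributes $O(\mathfrak r)$ to the quadratic form. So G\aa rding's inequality
gives, with a new $c>0$,
\begin{equation}\label{g1}
c\|G\|_{H^{1/2}}^2\le\langle T_{a\lambda}G,G\rangle
+\vartheta\re\langle T_{\mu\gamma\beta}G,G\rangle+C\mathfrak r .
\end{equation}
Modulo operators of order zero, $\sX$ and $\sY$ are skew-adjoint, they commute
with $T_{\mu\gamma}$, and $[\sX,\sY]=T_{i\beta}$. Therefore
\begin{align*}
2\re\langle iT_{\mu\gamma}\sX G,\sY G\rangle
&=\re\langle iT_{\mu\gamma}[\sX,\sY]G,G\rangle+O(\mathfrak r)\\
&=-\re\langle T_{\mu\gamma\beta}G,G\rangle+O(\mathfrak r).
\end{align*}
Expanding $\|\sY G+iT_{\mu\gamma}\sX G\|^2\ge0$, we find
\begin{equation}\label{g2}
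\re\langle T_{\mu\gamma\beta}G,G\rangle
\le\|\sY G\|^2+\|T_{\mu\gamma}\sX G\|^2+C\mathfrak r .
\end{equation}
Finally, $1-\kappa^2-\vartheta\mu^2\gamma^2\ge(1-\vartheta)\gamma^2>0$ and
$\|\sX G\|_{H^{-1/2}}^2\le C\mathfrak r$. G\aa rding's inequality of order zero
gives
\begin{equation}\label{g3}
\|T_\kappa\sX G\|^2+\vartheta\|T_{\mu\gamma}\sX G\|^2
\le(1-c)\|\sX G\|^2+C\mathfrak r .
\end{equation}
Combine \eqref{g1}--\eqref{g3} and apply Young's inequality to $\mathfrak r$.
This proves \eqref{melin}.
\end{proof}

\subsection{The linear estimate}
\begin{proposition}\label{lin}
Let $U$ solve \eqref{reg} on $[0,T]$, with $\cM_\ep\le M$ and
$\|\bc(t)-\bc_0\|_{W^{3,\infty}}\le\delta_0$. Let $k\ge0$, let
$\eta\in H^2_tH^k\cap H^1_tH^{k+2}$ be real, and assume that
$F=(\sP+\ep L)\eta\in L^2_tH^k$. Then
\[
e_k(\eta)(t)^2\le C_1e_k(\eta)(0)^2
+C(M)\int_0^t\big(e_k(\eta)^2+\|F\|_{H^k}^2\big)\,dt' ,
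\]
where $C_1$ depends only on $U_0$ and $k$.
\end{proposition}
\begin{proof}
By \eqref{comm}, it suffices to treat $k=0$. We write $G$ for $\eta$ and
multiply the equation by $\sV G$, where
\[
\sV=\sD-T_\kappa\sX .
\]
The operator $[\sD,\sX]$ has order zero. By \eqref{span},
\[
[\sV,\sY]=T_{\kappa_1}\sX+T_{\kappa_2}\sY-[T_\kappa,\sY]\sX+(\text{order }0).
\]
Hence $\|[\sV,\sY]G\|\le C(M)e_0(G)$. The operators $\sX$, $\sY$, $T_\kappa\sX$
and $\sD-\pa_t$ are skew-adjoint modulo order zero.

Write $\simeq$ for equality up to $C(M)e_0(G)^2$. Integration by parts gives
\begin{align*}
\langle(\sD^2-\sX^2)G,\sD G\rangle
&\simeq\tfrac12\tfrac d{dt}\big(\|\sD G\|^2+\|\sX G\|^2\big),\\
\langle\sD^2G,T_\kappa\sX G\rangle
&\simeq\tfrac d{dt}\langle\sD G,T_\kappa\sX G\rangle
-\langle\sD G,T_\kappa\sX\sD G\rangle
\simeq\tfrac d{dt}\langle\sD G,T_\kappa\sX G\rangle,\\
\langle\sX^2G,T_\kappa\sX G\rangle&\simeq0,\\
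-\langle\sY^2G,\sV G\rangle
&\simeq\langle\sY G,\sV\sY G\rangle\simeq\tfrac12\tfrac d{dt}\|\sY G\|^2,\\
\langle(T_{a\lambda}+\ep\Delta^2)G,\sV G\rangle
&\simeq\tfrac12\tfrac d{dt}\big(\langle T_{a\lambda}G,G\rangle
+\ep\|\Delta G\|^2\big).
\end{align*}
In the last line we used that $T_{a\lambda}-T_{a\lambda}^*$ has order zero,
$[\sV,T_{a\lambda}]$ has order one, and $[\sV,\Delta]$ has order two. Since
$\sV-\pa_t$ has order one, the remaining term satisfies
\[
-\ep\langle\Delta\pa_tG,\sV G\rangle
\ge\tfrac\ep2\|\na\sV G\|^2-C(M)\ep\|G\|_{H^2}^2 .
\]
Define
\begin{multline*}
\mathcal E=\|\sV G\|^2+\|\sX G\|^2-\|T_\kappa\sX G\|^2+\|\sY G\|^2
+\langle T_{a\lambda}G,G\rangle\\
+\ep\|\Delta G\|^2+C_0\|G\|^2 .
\end{multline*}
We also have $\frac d{dt}\|G\|^2\simeq2\langle\sD G,G\rangle\simeq0$. Adding
these relations yields
\[
\tfrac d{dt}\mathcal E\le C(M)\big(e_0(G)^2+\|F\|^2\big).
\]
By \eqref{melin}, $\mathcal E$ is equivalent to $e_0(G)^2$ with constants
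depending only on $U_0$. This proves the proposition.
\end{proof}

\section{Construction and uniqueness of the solution}
\subsection{Solving the regularized system}
For $\ep>0$, we use the norm
\[
\|f\|_{\mathcal F}=\|f\|_{L^\infty_tH^{s+5/2}}
+\|\pa_tf\|_{L^\infty_tH^{s+1/2}\cap L^2_tH^{s+3/2}}+\|\pa_t^2f\|_{L^2_tH^r}.
\]
For $|\xi|\ge1$, the roots of $\tau^2+\ep|\xi|^2\tau+\ep|\xi|^4$ are distinct.
They have modulus $\ep^{1/2}|\xi|^2$ and real part $-\frac\ep2|\xi|^2$. Solving
mode by mode shows that, if $\pa_t^2f+\ep Lf=F$ and $T\le1$, then
\begin{equation}\label{maxreg}
\|f\|_{\mathcal F}\le C_\ep\big(\|f(0)\|_{H^{s+5/2}}+\|\pa_tf(0)\|_{H^{s+1/2}}
+\|F\|_{L^2_tH^r}\big).
\end{equation}
Moreover, $(f,\pa_tf)$ is continuous with values in
$H^{s+5/2}\times H^{s+1/2}$.

If $f\in H^{s+3/2}$, Lemma \ref{ell} puts $\hh$ and $p$ in $H^{s+1}$. Thus every
state with $\cM_\ep\le M$ satisfies
\begin{equation}\label{Fb}
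\|\mathfrak F\|_{H^r}\le C(M,\ep)(1+\|\theta\|_{H^{s+1/2}}).
\end{equation}

Given $f$, a function $\theta$ of mean zero and a vector field $Z$, we write
$\mathbb P_{f,\theta}Z=Z-\na\phi$. Here $\phi$ solves the Neumann problem that
makes this field divergence free in $\Om_f^-$, tangent to $\Gamma^-$, and of
normal component $\theta$ along $N$.

\begin{proposition}\label{exreg}
Let $\ep>0$, and consider a state with $f_0\in H^{s+5/2}$,
$\theta_0\in H^{s+1/2}$ and $u_0,h_0\in H^s$. Then \eqref{reg} has a local
solution with $\|f\|_{\mathcal F}<\infty$, along which $\cM_\ep$ is continuous.
It can be continued as long as $\cM_\ep$ stays bounded.
\end{proposition}
\begin{proof}
Let $\mathcal K$ be the set of $(f,Z_+,Z_-)$ on $[0,T]$ with the following
properties. The initial values of $f,\pa_tf,Z_\pm$ are
$f_0,\theta_0,E_{f_0}(u_0\pm h_0)$. The mean of $\pa_tf$ is zero, and $Z_\pm$
are supported in $|x_3|\le5$. Finally,
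\[
\|f\|_{\mathcal F}\le K,\qquad\|Z_\pm\|_{L^\infty_tH^s}\le K,\qquad
\|\pa_tZ_\pm\|_{L^2_tH^{s-1}}\le K' .
\]
This set is convex and compact in $C([0,T];H^{s-1})$. For small $T$, its
interfaces stay uniformly away from the walls.

Given an element of $\mathcal K$, put
$z_\pm=\mathbb P_{f,\pa_tf}Z_\pm=Z_\pm-\na\phi_\pm$. This defines a family of
states. Solve
\[
\Delta\Pi=-\tr(\na z_+\na z_-),\qquad
N\cdot\ul{\na\Pi}=-\pa_t^2f-\mathcal Q,\qquad \pa_3\Pi=0\text{ on }\Gamma^- .
\]
The data are compatible by \eqref{mean}. Lemma \ref{ell} and \eqref{Fb} give
\[
\|z_\pm\|_{L^\infty_tH^s}+\|\mathfrak F\|_{L^\infty_tH^r}
+\|\na\Pi\|_{L^2_tH^s}\le C(K).
\]
Define $(\bar f,\bar Z_\pm)$, with the same initial values, by
\[
\pa_t^2\bar f+\ep L\bar f=\mathfrak F,\qquad
\pa_t\bar Z_\pm+E_fz_\mp\cdot\na\bar Z_\pm=-E_f\na\Pi .
\]
By \eqref{maxreg} and the transport estimate, the first two norms defining
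$\mathcal K$ are bounded by $e^{C(K)T}(C+C(K)\sqrt T)$, where $C$ depends only on
the data and $\ep$. The third is then bounded by $C(K)$. Choose $K$ large, then
$T$ small, and then $K'$. The resulting map sends $\mathcal K$ into itself.

The map is continuous. Indeed, along a convergent sequence in $\mathcal K$, the
coefficients and sources converge in lower norms (weakly in time for
$\na\Pi$). Every limit point of the images solves the limiting linear problems,
and these have unique solutions. Schauder's theorem now gives a fixed point.

At the fixed point, the field
\[
k_\pm=(\pa_t+z_\mp\cdot\na)z_\pm+\na\Pi=-(\pa_t+z_\mp\cdot\na)\na\phi_\pm
\]
is divergence free in $\Om_f^-$. By \eqref{kin}, it is tangent to the boundary.
It is therefore orthogonal to $\na\phi_\pm$, so
$\frac d{dt}\int_{\Om_f^-}|\na\phi_\pm|^2=0$. Since $\na\phi_\pm(0)=0$, we get
$\na\phi_\pm=0$ and $k_\pm=0$. The function $\pi=\Pi-p$ is harmonic, and
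$N\cdot\ul{\na\pi}=\mathfrak F-\pa_t^2f=\ep Lf$. Thus \eqref{reg} holds.

Continuity in time follows from the two linear equations. The time $T$ depends
only on $\ep$, the stated norms of the data and the distance to the walls. If
$\cM_\ep$ is bounded, then \eqref{maxreg}, \eqref{Fb} and Gronwall's inequality
bound these norms. The solution can then be continued.
\end{proof}

\subsection{Uniform bounds and the limit system}
Let $U_0$ satisfy \eqref{S}. Consider a solution from Proposition \ref{exreg}
with
\begin{equation}\label{init}
\cM_\ep(0)\le M_1,\qquad\|\bc(0)-\bc_0\|_{W^{3,\infty}}\le\delta_0/2 .
\end{equation}
Suppose that $\cM_\ep\le M$ on $[0,t]$, and that $t\le T(M,M_1)$ is small. By
Lemma \ref{low}, $\|\bc-\bc_0\|_{W^{3,\infty}}\le\delta_0$ on $[0,t]$. The same
lemma bounds the $H^{s-1}$ norms of $f,u,h,\hh$, and
$(1-\|f\|_{L^\infty})^{-1}$, by $C(M_1)$.

By \eqref{good}, $e_r(f)\le C(M)$ on $[0,t]$ and $e_r(f)(0)\le C(M_1)$.
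Propositions \ref{main} and \ref{lin}, together with \eqref{vort}, give
\[
e_r(f)^2+\|\curl z_\pm\|_{H^{s-1}}^2\le C(M_1)+C(M)t .
\]
For small $T$, the right-hand side is bounded in terms of $M_1$ alone. This
controls $\|f\|_{H^s}$ and $\ep^{1/2}\|f\|_{H^{s+3/2}}$. Then \eqref{good} and
Lemma \ref{rec} control $z_\pm$ and $\hh$ in $H^s$. Thus $\cM_\ep\le C_*(M_1)$.
Take $M=2C_*(M_1)$, with $C_*\ge M_1$. A continuity argument shows that the
solution exists, with $\cM_\ep\le M$, on an interval $[0,T]$ independent of
$\ep$.

Next we approximate the data. Let $(f,u,h)$ be a state close to $U_0$ with
$\cM\le\cM(U_0)+1$, and let $\mathsf S_n$ be a smooth Fourier cutoff at
frequency $n$. Put
\[
f_n=\mathsf S_nf,\qquad\theta_n=\mathsf S_n\theta,\qquad
z_{n,\pm}=\mathbb P_{f_n,\theta_n}E_fz_\pm ,
\]
and let $\hh_n$ be the vacuum field of $f_n$. These fields belong to $H^s$. They
are uniformly bounded in $H^{s-1}$, and so are their curls. By the Lipschitz
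dependence in low norms, their traces differ from $\ul z_\pm,\ul\hh$ by
$O(n^{-1})$ in $L^\infty$. Omitting the index $\pm$, we have
\[
\theta_n+T_{\ul z_n}\cdot\na f_n
=\mathsf S_n(\theta+T_{\ul z}\cdot\na f)+[T_{\ul z}\cdot\na,\mathsf S_n]f
+T_{\ul z_n-\ul z}\cdot\na f_n .
\]
All three terms are uniformly bounded in $H^r$. For the first we use
\eqref{good}, and for the last we use $\|f_n\|_{H^{r+1}}\le Cn$. The same
argument applies to $T_{\ul\hh_n}\cdot\na f_n$. By \eqref{good} and Lemma
\ref{rec}, the approximate states have $\cM$ uniformly bounded. They converge in
$H^{s-1}$ by interpolation. Choose $\ep_n\to0$ with
$\ep_n\|f_n\|_{H^{s+3/2}}^2\le1$. Then \eqref{init} holds for large $n$, with
$M_1$ depending only on $\cM(U_0)$.

Lemma \ref{low} and the Arzel\`a--Ascoli theorem give the following compactness
statement.
\begin{quote}
(C) Let $U_n$ solve \eqref{reg} on $[0,T]$ with $\cM_{\ep_n}\le M$, where
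$\ep_n\ge0$ and $\ep_n\to0$. Then a subsequence converges in
$C([0,T];H^{s-1})$ to a solution of \eqref{mhd}--\eqref{bc} with $\cM\le M$.
\end{quote}
Here $\na\pi_n\to0$, and the bound passes to the limit by weak lower
semicontinuity. This proves uniform solvability. Continuous dependence follows
from (C) once uniqueness is known.

\subsection{Uniqueness}
Let $U$ be the solution just constructed, and let $U^*$ be another $H^s$
solution with the same data. Extend $z_\pm^*,p^*,\hh^*$ by $E_{f^*}$, and let
$\hat p^*=\frac12|\hh^*|^2$. On $\T^2$, $\Om_f^-$ and $\Om_f^+$, define
\[
\eta=f-f^*,\quad w_\pm=z_\pm-z_\pm^*,\quad q=p-p^*,\quad
\hat w=\hh-\hh^*,\quad\hat q=\hat p-\hat p^* .
\]
With $\ep=0$, put
\[
d=e_{7/2}(\eta)+\sum_\pm\big(\|w_\pm\|+\|\curl w_\pm\|_{H^3}\big).
\]
Constants now depend on both solutions. Note that
$\|\eta\|_{H^4}+\|\pa_t\eta\|_{H^3}\le Cd$. By \eqref{A1}, $D\eta$, $X\eta$ and
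$Y\eta$ are $O(d)$ in $H^{7/2}$.

The extended functions satisfy the interior equations up to residuals that are
bounded in $W^{5,\infty}$ and vanish on $\Om_{f^*}^\pm$. On $\Om_f^\pm$, the
derivatives of these residuals up to order four are bounded by $C|\eta|$. The
residuals are thus $O(d)$ in $H^4$.

Taylor's formula in $x_3$, applied to the boundary conditions of $U^*$, gives
\begin{equation}\label{bd}
\begin{gathered}
\ul w_\pm\cdot N^*=(D\pm X)\eta+b_\pm\eta,\qquad
\ul{\hat w}\cdot N^*=Y\eta+\hat b\eta,\\
\ul q-\ul{\hat q}=a^*\eta+b_0\eta^2 .
\end{gathered}
\end{equation}
The coefficients are bounded in $H^6$, and $\pa_tb_\pm$ is bounded in $H^5$.
Since $N-N^*=O(d)$ in $H^3$, Lemma \ref{ell} shows that
$w_\pm,\hat w,\hat q,q$ are $O(d)$ in $H^3$.

It follows that each of $\eta$, $\na\eta$, $\ul w_\pm$, $\ul{\hat w}$,
$\ul{\na q}$, $\ul{\na\hat q}$ and $a-a^*$ is $O(d)$ in $L^\infty$ and bounded
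in $H^5$. By the Moser inequality, any product of two of them is $O(d)$ in
$H^5$. Up to such errors, we may replace $N^*$ by $N$ and $a^*$ by $a$, and drop
$b_0\eta^2$. A second application of Lemma \ref{ell} gives
\[
\|(w_\pm,q)\|_{H^4}+\|(\hat w,\hat q)\|_{H^4}+\|\Delta q\|_{H^3}
+\|\Delta\hat q\|_{H^3}\le Cd .
\]
Subtracting the interior equations, we then obtain
\begin{equation}\label{diff}
\|(\pa_t+z_\mp\cdot\na)w_\pm+\na q\|_{H^4}
+\|\hh\cdot\na\hat w-\na\hat q\|_{H^4}\le Cd .
\end{equation}
Apply $D\mp X$ and $Y$ to the first two identities in \eqref{bd}. Then use
\eqref{diff}, and \eqref{pa1} with $k=5$. Modulo $O(d)$ in $H^{7/2}$,
\[
(D^2-X^2-Y^2)\eta=-N\cdot\ul{\na q}-N\cdot\ul{\na\hat q}
=-T_\lambda(\ul q-\ul{\hat q})=-T_{a\lambda}\eta .
\]
By \eqref{A1}, replacing $D,X,Y$ by $\sD,\sX,\sY$ produces errors of the same
size. Hence $\|\sP\eta\|_{H^{7/2}}\le Cd$.

Proposition \ref{lin} now estimates $e_{7/2}(\eta)$. Transport estimates for
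\eqref{diff} and its curl handle the rest of $d$. Since $d(0)=0$, we get
$d(t)^2\le C\int_0^td^2$, and so $d=0$. Theorem \ref{thm1} is proved.

\section{Ill-posedness}
\subsection{A model equation}
Let $P_1,P_2$ be real linear combinations of $y_j$ and $-i\pa_{y_j}$ on $\R^2$,
with $[P_1,P_2]=-i\beta$. For real constants $\alpha,\beta,m$, consider
\begin{equation}\label{model}
w''+\big(P_1^2+(P_2+\alpha\tau)^2+m\big)w=0,\qquad w(0)=0,\quad w'(0)=g .
\end{equation}
We call a distributional solution \emph{bounded} if
\[
\sup_{\tau\ge0}\big(\|w\|+\|w'\|+\|P_1w\|+\|(P_2+\alpha\tau)w\|\big)<\infty .
\]

\begin{lemma}\label{liou}
Assume that $|\alpha|>|\beta|$, or that $|\alpha|<|\beta|$ and
$m+\sqrt{\beta^2-\alpha^2}\le0$. Then there is $g\in L^2$ for which
\eqref{model} has no bounded solution.
\end{lemma}
\begin{proof}
Every linear symplectic change of $(y,-i\na_y)$ is induced by a unitary operator
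that preserves the Schwartz class \cite[Theorem 18.5.9]{Ho3}. We use this to
normalize $P_1,P_2$.

\emph{Case 1: $\beta=0$, $\alpha\ne0$.} We may assume that $P_1,P_2$ are
multiplications by real linear functions. For almost every $y$, a bounded
solution satisfies $w''+\omega^2w=0$, where
$\omega^2=P_1(y)^2+(P_2(y)+\alpha\tau)^2+m$. For large $\tau$, put
\[
I=\omega^{-1}|w'|^2+\omega|w|^2+\omega'\omega^{-2}\re(w'\bar w).
\]
Then $I'=(\omega'\omega^{-2})'\re(w'\bar w)=O(\tau^{-3})I$. If $g(y)\ne0$, it
follows that $I$ has a positive limit, so $|w'|^2+\omega^2|w|^2\to\infty$. By
Fatou's lemma, no $g\ne0$ has a bounded solution.

If $\beta\ne0$, we may assume that $P_1=\pm i\pa_{y_1}$ and $P_2=|\beta|y_1$.
Since only $P_1^2$ enters the equation, we may also take $\beta>0$. Choose $g$
of product form and pair with a fixed test function in $y_2$. This reduces the
problem to
\begin{equation}\label{KG}
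w_{\tau\tau}-w_{yy}+(\zeta^2+m)w=0,\qquad \zeta=\beta y+\alpha\tau,\quad y\in\R .
\end{equation}
Take a nonzero datum $g\ge0$ in $C_c^\infty(-1,1)$. The solution is unique,
real, smooth, and supported in $|y|\le1+\tau$. For every other smooth solution
$\psi$, the quantity $W(\psi)=\int(w_\tau\psi-w\psi_\tau)\,dy$ is constant and
equals $\int g\,\psi(0,y)\,dy$. Suppose that $w$ is bounded.

\emph{Case 2: $|\alpha|>\beta>0$.} On the support of $w$ we have
$|\zeta|\ge(|\alpha|-\beta)\tau-\beta$. Since $\|\zeta w\|$ is bounded,
$\|w(\tau)\|\to0$. For $\epsilon>0$, the translate
$\psi(\tau,y)=w(\tau+\beta\epsilon,y-\alpha\epsilon)$ also solves \eqref{KG}.
Letting $\tau\to\infty$ gives $W(\psi)=0$. But at $\tau=0$ we find
$W(\psi)=\beta\epsilon\|g\|^2+O(\epsilon^2)$, which is nonzero for small
$\epsilon$.

\emph{Case 3: $|\alpha|<\beta$.} Put $\nu=\sqrt{\beta^2-\alpha^2}$ and
$\omega=\sqrt{-m-\nu}\ge0$. Use the Lorentz coordinates
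\[
y'=\frac\zeta\nu,\qquad
t'=\frac{\beta\tau+\alpha y}\nu=\frac\nu\beta\tau+\frac{\alpha}{\beta\nu}\zeta .
\]
In them, the operator in \eqref{KG} is
$\pa_{t'}^2-\pa_{y'}^2+\nu^2y'^2+m$. Hence
$\psi=e^{-\zeta^2/(2\nu)}e^{-\omega t'}$ is a solution, and $W(\psi)>0$.

If $\omega>0$, then $\psi$ and $\psi_\tau$ tend to zero in $L^2$. This forces
$W(\psi)=0$. If $\omega=0$, then $t'\psi$ is also a solution, and the
boundedness of $w$ gives $W(t'\psi)=\frac\nu\beta\tau W(\psi)+O(1)$. Since
$W(t'\psi)$ is constant, again $W(\psi)=0$. Both conclusions are
contradictions.
\end{proof}

\subsection{The high frequency limit}
We prove part 1 of Theorem \ref{thm2}. Translate the given point of $\Sigma$ to
$(0,\xi_0)$. Let $\alpha$, $\beta$ and $m=a\lambda$ now denote the values at
that point for $U_0$. Suppose that part 1 fails for some $\delta,T,M$. We shall
show that \eqref{model} has a bounded solution for every $g$.

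\emph{Step 1: the data.} For $\varphi\in C_c^\infty(\R^2)$ and large $n$, define
on $\T^2$
\[
S_n\varphi(x')=n^{1/2}e^{in\xi_0\cdot x'}\varphi(n^{1/2}x').
\]
Fix $g\in C_c^\infty$. Let $\theta^{(n)}$ be $2\Lambda^{-r}\re S_ng$ minus its
mean. Let $\phi_n$ be harmonic in $\Om_{f_0}^-$, with
$N\cdot\ul{\na\phi_n}=\theta^{(n)}$ and $\pa_3\phi_n=0$ on $\Gamma^-$. Since
$f_0\in H^{s+1}$, Lemma \ref{ell} gives $\|\na\phi_n\|_{H^s}\le C\|g\|$. Also
$\na\phi_n\to0$ in $H^{s-1}$.

If $\|g\|$ is small enough, the data $(f_0,u_0+\na\phi_n,h_0)$ therefore have
solutions $U_n$ on $[0,T]$ with $\cM\le M$. Their coefficients satisfy
$\bc_n(0)\to\bc_0$ in $W^{3,\infty}$, where $\bc_0$ belongs to $U_0$. Put
$G=\Lambda^rf_n$, and let all operators below refer to $U_n$. Proposition
\ref{main}, \eqref{good} and \eqref{comm} give
\begin{equation}\label{Gb}
\|\sP G\|+\|(\sD G,\sX G,\sY G)\|+\|G\|_{H^{1/2}}\le C(M)\quad\text{on }[0,T].
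\end{equation}

\emph{Step 2: transported wave packets.} Let $\Phi_n(t)$ be the flow of
$\ul u_n$. At time $t=\tau/\sqrt n$, put
\[
\psi[\varphi]=(S_n\varphi)\circ\Phi_n(t)^{-1},\qquad\text{so that }
D\psi[\varphi]=0 .
\]
All error terms below are uniform for bounded $\tau$. We have
$\Phi_n(t)^{-1}-\mathrm{Id}=O(t)$ in $C^3$. Hence
$\psi[\varphi]=S_n\tilde\varphi$, where $\tilde\varphi$ is bounded in $C^2$ and
supported in a fixed ball. Lemma \ref{packet} applies and gives
\begin{equation}\label{pn}
\|\psi[\varphi]\|=\|\varphi\|+o(1),\qquad
\|\psi[\varphi]\|_{H^{-1/2}}=n^{-1/2}(\|\varphi\|+o(1)).
\end{equation}
This is uniform for $\varphi$ bounded in $C^2$ with support in a fixed ball.

Since $[D,X]=0$, the pull-back of $X$ by $\Phi_n(t)$ is $\ul h_0\cdot\na$. Since
$[D,Y]=A\cdot\na$, Lemma \ref{low} shows that the pull-back of $Y$ has
coefficients $\ul\hh_0+tA_n(0)+O(t^2)$ in $C^2$. Let $\ell_1,\ell_2$ be the
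differentials at $0$ of $\ul h_0\cdot\xi_0$ and $\ul\hh_0\cdot\xi_0$. Both
functions vanish at $0$. Define
\[
P_1=-i\ul h_0(0)\cdot\na_y+\ell_1(y),\qquad
P_2=-i\ul\hh_0(0)\cdot\na_y+\ell_2(y).
\]
Then $[P_1,P_2]=-i\beta$. Taylor expansion gives
\begin{equation}\label{XY}
\begin{aligned}
X\psi[\varphi]&=n^{1/2}\psi[iP_1\varphi+o(1)],\\
Y\psi[\varphi]&=n^{1/2}\psi[i(P_2+\alpha\tau)\varphi+o(1)],
\end{aligned}
\end{equation}
where the errors tend to zero in $C^2$ and have fixed support.

\emph{Step 3: the limit equation.} Define distributions $w_n(\tau)$ and
$v_n(\tau)$ by
\[
\langle w_n,\varphi\rangle=n^{1/2}\langle G,\psi[\varphi]\rangle,\qquad
\langle v_n,\varphi\rangle=\langle\sD G,\psi[\varphi]\rangle .
\]
By \eqref{Gb} and \eqref{pn}, both pairings are at most
$C(M)\|\varphi\|+o(1)$ in modulus.

The operators $\sX^*+X$, $\sY^*+Y$ and $(T_{\ul u}\cdot\na)^*+\ul u\cdot\na$ are
bounded on $L^2$ and on $H^{-1/2}$. Together with \eqref{XY}, this gives
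\begin{equation}\label{xg}
\begin{aligned}
\langle\sX G,\psi[\varphi]\rangle&=-\langle w_n,iP_1\varphi\rangle+o(1),\\
\langle\sY G,\psi[\varphi]\rangle
&=-\langle w_n,i(P_2+\alpha\tau)\varphi\rangle+o(1).
\end{aligned}
\end{equation}
Together with $D\psi[\varphi]=0$ and \eqref{Gb}, it also gives
\begin{align*}
\pa_\tau\langle w_n,\varphi\rangle&=\langle v_n,\varphi\rangle+o(1),\\
\pa_\tau\langle v_n,\varphi\rangle
&=n^{-1/2}\langle(\sX^2+\sY^2-T_{a\lambda})G,\psi[\varphi]\rangle+o(1).
\end{align*}
Move one factor $\sX$ or $\sY$ onto the packet, and use \eqref{XY} and
\eqref{xg}. We obtain
\[
n^{-1/2}\langle(\sX^2+\sY^2)G,\psi[\varphi]\rangle
=-\langle w_n,(P_1^2+(P_2+\alpha\tau)^2)\varphi\rangle+o(1).
\]
The operator $\Lambda^{-1/2}T_{a\lambda}^*$ has order $\frac12$ and principal
symbol $|\xi|^{-1/2}a\lambda$. The value of $a\lambda$ at $(t,0,\xi_0)$ tends to
$m$. Lemma \ref{packet} therefore gives
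\[
\|(T_{a\lambda}^*-nm)\psi[\varphi]\|_{H^{-1/2}}=o(n^{1/2}).
\]
Hence
$n^{-1/2}\langle T_{a\lambda}G,\psi[\varphi]\rangle
=m\langle w_n,\varphi\rangle+o(1)$.

At $t=0$, the function $G=\Lambda^rf_0$ is a fixed element of $H^{3/2}$. Thus
$w_n(0)\to0$. Moreover,
\[
\sD G(0)=\Lambda^r\theta^{(n)}+\Lambda^r\theta_0+T_{\ul u_n}\cdot\na\Lambda^rf_0 .
\]
The second term is a fixed element of $L^2$, and the third is bounded in
$H^{1/2}$. Their pairings with $S_n\varphi$ tend to zero. So $v_n(0)\to g$.

By the Arzel\`a--Ascoli theorem and a diagonal argument, a subsequence of $w_n$
converges in distributions, locally uniformly in $\tau\ge0$, to a solution $w$
of \eqref{model}. The bounds on $w_n,v_n$ and \eqref{xg} show that
\[
\|w\|+\|w'\|+\|P_1w\|+\|(P_2+\alpha\tau)w\|\le C(M)\qquad\text{for all }\tau\ge0 .
\]
This holds for all $g\in C_c^\infty$ in a fixed ball of $L^2$. By scaling and
weak limits, \eqref{model} has a bounded solution for every $g\in L^2$. This
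contradicts Lemma \ref{liou} and proves part 1.

\subsection{Generic nonexistence and proof of Corollary \ref{cor}}
With $f_0,h_0$ fixed, $\Sigma$ and $\beta$ do not depend on $u_0$, while
$\alpha$ and $a$ depend continuously on it. The strict conditions of part 2
therefore hold on an open neighborhood $\mathcal O\subset\mathcal X$ of $u_0$.
Let $\mathcal K_j$ be the set of velocities that have a solution on $[0,1/j]$
with $\cM\le j$. By (C), this set is closed. By part 1, it has no interior point
in $\mathcal O$. Baire's theorem shows that
$\mathcal O\setminus\bigcup_j\mathcal K_j$ is a dense $G_\delta$ subset of
$\mathcal O$. This proves part 2.

For Corollary \ref{cor}, the only case not covered by the two theorems is that
$|\alpha|=|\beta|$ at some $(x_0',\xi_0)\in\Sigma$. Let $V$ be a smooth planar
vector field. Take $\chi\in C_c^\infty(\R)$ with small support, $\chi(0)=0$ and
$\chi'(0)=1$. With $y=x_3-f_0(x')$, put
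\[
v=\big(\chi'(y)V,\ \chi'(y)V\cdot\na f_0-\chi(y)\dv V\big).
\]
Then $v\in\mathcal X$ and $\ul v\cdot N=0$. Adding $\epsilon v$ to $u_0$ leaves
$\theta$, $\pa_t\hh$ and $\beta$ unchanged. It changes $A$ by
$\epsilon(V\cdot\na\ul\hh-YV)$.

Since $\ul\hh(x_0')\ne0$, we can choose $V$ with $V(x_0')=0$ and
$\xi_0\cdot YV(x_0')\ne0$. Then \eqref{U1} holds for arbitrarily small
$\epsilon$ of a suitable sign. Theorem \ref{thm2}, applied to these perturbed
states, excludes uniform solvability at $U_0$.

\section{Further discussion}
\subsection{Case $\mathfrak g=0$}
Gravity is not needed for the Taylor sign condition to coexist with
\eqref{U1}. Take $J$ constant, $f_0=0$, $\hh_0=e_1$, $h_0=0$ and
\[
u_0=\na\big(\cos x_2\cosh(1+x_3)\big)+c\sin x_1\,e_2 .
\]
When $c=0$, we have $\Delta p=-|\na u_0|^2$, and $p$ is constant on
$\Gamma_{f_0}$. Hopf's lemma gives $a>0$ everywhere. This remains true for small
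$c\neq0$. Since $\theta$ depends only on $x_2$, \eqref{dth} gives
$\pa_t\hh=0$. At $\xi=e_2$ we therefore have $\beta=0$ and $\alpha=-c\cos x_1$,
so \eqref{U1} holds.

\subsection{Zero surface tension limit}
Add the term $-\sigma\dv\big(\na f/\sqrt{1+|\na f|^2}\big)$ to the boundary
value of $p$. Suppose that, for fixed data and a sequence $\sigma\to0$, there
are solutions on a common interval with $\cM\le M$. The added term tends to zero
in $H^{s-2}$, so the proof of (C) gives an $H^s$ solution with $\sigma=0$. For
the generic data of Theorem \ref{thm2}, this is impossible. Thus, in the present
geometry, the uniform estimates asked for in \cite{LX} do not follow from the
Taylor sign condition.

\subsection{Remaining questions}
Theorem \ref{thm2} concerns the persistence of $H^s$ regularity. Under
\eqref{U1}, it does not exclude solutions that are less regular than their data,
and we do not study those. The two theorems also leave out the case where
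\eqref{S} fails only at zeros of $\hh_0$ at which $|\alpha|=|\beta|$. This
includes $\hh\equiv0$, where the Taylor sign condition is known to suffice. We
have not optimized the bound $s\ge10$, and we do not prove continuity of the
flow in the top norm.

\appendix
\section{}
\subsection{Paradifferential operators}
We use the calculus of \cite{Met}, summarized in \cite[Section 3.1]{ABZ}, on
$\T^2$. The class $\Gamma^k_\varrho$ consists of the symbols of order $k$ in
$\xi$ with $W^{\varrho,\infty}$ regularity in $x'$. An operator has order $k$ if
it maps $H^j$ to $H^{j-k}$ for all $j$. The operator norms below are controlled
by finitely many seminorms of the symbols.
\begin{itemize}
\item If $b\in\Gamma^k_0$, then $T_b$ has order $k$. If $b\in\Gamma^k_1$, then
$T_b^*-T_{\bar b}$ has order $k-1$.
\item If $b\in\Gamma^k_1$ and $c\in\Gamma^l_1$, then $T_bT_c-T_{bc}$ has order
$k+l-1$. If $b\in\Gamma^k_2$ and $c\in\Gamma^l_2$, then
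$T_bT_c-T_{bc-i\pa_\xi b\cdot\pa_{x'}c}$ has order $k+l-2$.
\item (G\aa rding's inequality.) If $b\in\Gamma^k_1$ is real and
$b\ge c|\xi|^k$ with $c>0$, then
\[
\re\langle T_bG,G\rangle\ge\tfrac c2\|G\|_{H^{k/2}}^2-C\|G\|_{H^{(k-1)/2}}^2 .
\]
\item For functions $b,c$, the remainder $R(b,c)=bc-T_bc-T_cb$ satisfies
$\|R(b,c)\|_{H^{j+k-1}}\le C\|b\|_{H^j}\|c\|_{H^k}$ when $j+k>1$. In
particular,
\begin{equation}\label{A1}
\|(b-T_b)c\|_{H^j}\le C\|b\|_{H^j}\|c\|_{H^2},\qquad j\ge0 .
\end{equation}
\item If $b\in W^{1,\infty}$, then $b-T_b$ maps $H^{-1/2}$ to $L^2$. If
$b\in W^{3,\infty}$, then $(b-T_b)\na$ is bounded on $H^j$ for $|j|\le1$.
\end{itemize}

\subsection{Wave packets}
\begin{lemma}\label{packet}
Let $\varphi$ range over a bounded subset of $C^2$, with support in a fixed
ball. If $b\in\Gamma^k_1$ is homogeneous of degree $k=\pm\frac12$, then
\[
\|T_bS_n\varphi-n^kb(0,\xi_0)S_n\varphi\|\le Cn^{k-1/2}.
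\]
The same estimate holds with $\Lambda^k$ in place of $T_b$ and $1$ in place of
$b(0,\xi_0)$.
\end{lemma}
\begin{proof}
Put $\psi=S_n\varphi$. Then $\|(\na-in\xi_0)^j\psi\|\le Cn^{j/2}$ for $j\le2$. A
Fourier multiplier $\mathfrak m$ of order $k$ satisfies
\[
|\mathfrak m(\xi)-\mathfrak m(n\xi_0)|
\le Cn^{k-1}|\xi-n\xi_0|+Cn^{k-3/2}|\xi-n\xi_0|^2 .
\]
This proves the claim for multipliers, and in particular
$\|\psi\|_{H^{-1/2}}\le Cn^{-1/2}$.

If $c(x')$ is Lipschitz, then $(c-T_c)\psi$ and $(c-c(0))\psi$ are
$O(n^{-1/2})$ in $L^2$. This proves the claim for $b=c(x')\mathfrak m(\xi)$. A
general $b$ is a rapidly convergent sum of such symbols, by Fourier expansion in
the angle of $\xi$.
\end{proof}

\end{document}
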